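\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate,fullpage,hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\mathbb{Q}^{\textup{al}}}
\newcommand{\an}{{\textup{an}}}
\newcommand{\Lap}{\mathcal{L}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\newcommand{\defi}[1]{\textsf{#1}}

\title{Uniform boundedness for Belyi maps with rational cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G32, 14G22, 11F06}

\begin{document}

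\begin{abstract}
We prove that only finitely many Belyi maps of a given genus have all of their cusps defined over number fields of bounded degree. The corresponding statement holds for the subgroups of every noncocompact hyperbolic triangle group, and it fails for every Euclidean one. We deduce it from an arithmetic refinement of the Riemann--Hurwitz formula, which also improves the inequalities of Mason--Stothers, Davenport, and Szpiro when the roots have bounded degree.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

A finite-index subgroup $\Gamma$ of a triangle group determines a curve $X(\Gamma)$ over $\Qbar$, a Belyi map on it, and a finite set of cusps and elliptic points. Grothendieck \cite{Grothendieck} asked how the arithmetic of these objects reflects the combinatorics of $\Gamma$. For Euclidean triangle groups, Radosevich--Voight \cite{RV} compute the Belyi map by descending an isogeny of elliptic curves. Their description shows that the arithmetic can stay trivial while the combinatorics grows: there are subgroups of genus $0$ and arbitrarily large index whose elliptic points are all rational.

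Can this happen for a hyperbolic group? For congruence subgroups of $\mathrm{PSL}_2(\Z)$ the obstruction is already geometric, since only finitely many have a given genus (Dennin \cite{Dennin}, Zograf \cite{Zograf}). But each genus contains infinitely many noncongruence subgroups \cite{Jones}, and individual examples have to be computed one at a time \cite{BMR}. Moreover, the field of definition of the map need not grow with its degree: by Belyi's theorem \cite{Belyi}, any finite subset of $\PP^1(\Q)$ lies among the cusps of a Belyi map over $\Q$. The work of Raynaud \cite{Raynaud} and Wewers \cite{Wewers} gives precise information on fields of definition at a prime that divides the order of the monodromy group exactly once, and Zapponi \cite{Zapponi} relates the degree to the primes of bad reduction.

Here we give a negative answer for every hyperbolic triangle group with a cusp, with no hypothesis on monodromy or reduction. The statement has the same shape as uniform boundedness of torsion on elliptic curves \cite{Merel}, with cusps in place of torsion points.

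\subsection{Main result}

Let $a,b,c \in \Z_{\geq 2}\cup\{\infty\}$ and put $\chi := 1-1/a-1/b-1/c$. The triple is \defi{hyperbolic} if $\chi>0$. Define $m(t):=a,b,c$ for $t=0,1,\infty$, and $m(t):=1$ at all other points of $\PP^1$.

Let $X$ be a smooth, projective, geometrically integral curve of genus $g$ over a number field $K$. Let $\varphi\colon X_{\Qbar}\to\PP^1_{\Qbar}$ be a morphism of degree $d\geq1$, not necessarily defined over $K$. For $P\in X(\Qbar)$, write $e_P$ for the ramification index and, with $m=m(\varphi(P))$, put
\[ m_P := \frac{m}{\gcd(m,e_P)}, \qquad \rho_P := \frac{e_P}{m}-\frac{1}{m_P}\geq 0. \]
If $m=\infty$, then we set $m_P=\infty$ and $\rho_P=0$, and we call $P$ a \defi{cusp} of \defi{width} $e_P$. Let $S$ be the set of \defi{cone points}, those with $m_P>1$. The Riemann--Hurwitz formula reads
\begin{equation}\label{eqn:RH}
2g-2+\sum_{P\in S}\Bigl(1-\frac1{m_P}\Bigr)=\chi d+R, \qquad\text{where } R:=\sum_{P}\rho_P.
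\end{equation}
We have $R=0$ exactly when $\varphi$ is the Belyi map of a subgroup $\Gamma\leq\Delta(a,b,c)$ of index $d$. In that case $S$ is the set of cusps and elliptic points of $\Gamma$. For $N\geq1$, let
\[ n_N := \#\{P\in S : [K(P):K]>N\}. \]

\begin{theorem}\label{thm:main}
Let $(a,b,\infty)$ be hyperbolic and let $N\geq1$. There is an effectively computable constant $C=C(a,b,N)$ such that every $X$ and $\varphi$ as above with $[K:\Q]\leq N$ satisfy
\[ d\leq C\,(1+R+n_N+g\log g). \]
\end{theorem}

Here $g\log g=0$ when $g=0$. For Belyi maps, the bound can be made uniform in the triple, and it then covers all but finitely many cocompact groups as well.

\begin{theorem}\label{thm:groups}
For each $N\geq1$ there are constants $c_N$ and $C_N$ with the following property. Let $(a,b,c)$ be hyperbolic with $c_N\leq\max(a,b,c)\leq\infty$, and let $\Gamma\leq\Delta(a,b,c)$ have index $d$ and genus $g$. Then for every model of $X(\Gamma)$ over a number field of degree at most $N$,
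\[ d\leq C_N(1+n_N+g\log g). \]
In particular, such a group $\Delta(a,b,c)$ has only finitely many subgroups of genus $g$ whose cusps and elliptic points are each defined over a number field of degree at most $N$.
\end{theorem}

This applies to $\mathrm{PSL}_2(\Z)=\Delta(2,3,\infty)$. It also applies to $\Delta(\infty,\infty,\infty)$, and hence to all Belyi maps, with cusps $\varphi^{-1}(\{0,1,\infty\})$. In genus $0$ we obtain a statement about every planar dessin.

\begin{corollary}\label{cor:planar}
For each $N$ there exists $\varepsilon>0$ such that, for every Belyi map $\varphi\in\Qbar(x)$ of degree $d$, at least $\varepsilon d-1$ of the $d+2$ points of $\varphi^{-1}(\{0,1,\infty\})$ have degree greater than $N$ over $\Q$.
\end{corollary}

The term $R$ in Theorem \ref{thm:main} gives information about three classical inequalities, due to Mason--Stothers \cite{Mason,Stothers}, Davenport \cite{Davenport}, and Szpiro \cite{Szpiro}. Each is attained over $\Qbar$, in arbitrarily large degree, by Belyi maps. For a finite set $Z\subset\PP^1(\Qbar)$, let $|Z|_N$ be its cardinality with the points of degree greater than $N$ over $\Q$ counted twice.

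\begin{corollary}\label{cor:abc}
For each $N$ there exists $\varepsilon>0$ such that the following statements hold.
\begin{enumerate}[\upshape (a)]
\item Let $A,B\in\Qbar[x]$ be coprime with $\max(\deg A,\deg B)=d\geq1$. Then the set $Z$ of roots of $AB(A+B)$ has $|Z|_N\geq(1+\varepsilon)d$.
\item Let $A,B\in\Qbar[x]$ be coprime of degrees $2k,3k$ with $k\geq 1$. Then the set $Z$ of roots of $A^3-B^2$ has $|Z|_N\geq(1+\varepsilon)k$.
\item Let $Z$ be the set of bad places of a semistable elliptic curve over $\Qbar(x)$ whose minimal discriminant has degree $d\geq1$. Then $|Z|_N\geq(1+\varepsilon)d/6$.
\end{enumerate}
\end{corollary}

The classical bounds are $\#Z\geq d+1$, $\#Z\geq k+1$, and $\#Z\geq d/6+2$. So none of them is asymptotically sharp when $Z$ consists of rational points.

\begin{remark}
Our results fall short in three respects. For each $N$, finitely many cocompact groups are not covered, $\Delta(2,3,7)$ among them. The term $g\log g$ is within a logarithm of optimal (Example \ref{ex:genus}), but we do not remove the logarithm. Finally, we bound the degrees of the cusps from below, not the degree of the field of moduli of $\varphi$.
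\end{remark}

\subsection{Proof sketch}

The widths of the cusps are integers that do not depend on a choice of prime. We estimate them at two different primes and compare.

At a prime $p$, consider the dual graph of the stable reduction of $(X,S)$. If most cone points are rational over a fixed $p$-adic field, then most of this graph has bounded valency and edges that are not too short. The map $\varphi$ gives two piecewise linear functions on the graph. The first, $h$, has the widths among its slopes. The second, $u$, is a variant of the different function of Cohen--Temkin--Trushin \cite{CTT}, and its Laplacian is a local form of \eqref{eqn:RH}. Because $\chi>0$, this Laplacian equation bounds $u$ at most vertices, independently of $p$.

Starting from almost any vertex and walking in a direction in which $u$ increases, we soon reach a component on which $\varphi$ reduces to an inseparable map. This has two consequences. First, most widths are at most a constant $B_p$. Second, inseparable components are plentiful, and for large $p$ they force a positive proportion of the widths to be at least a constant times $p$. If the second prime is much larger than the bound $B_p$ from the first, the two conclusions conflict.

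For curves of positive genus we use Stoll's covering of the $p$-adic points by discs and annuli \cite{Stoll}. Combining it with the slope formula for differentials is an idea from the work of Katz--Rabinoff--Zureick-Brown \cite{KRZB} on Chabauty's method.

\subsection{Contents}

Section \ref{sec:skeletons} constructs the functions $h$ and $u$ and describes the graph spanned by rational points. Section \ref{sec:estimates} contains the two estimates for widths and ends with the proof of Theorem \ref{thm:main}. In section \ref{sec:examples} we deduce the other results and give examples.

\section{Skeletons and slopes}\label{sec:skeletons}

In this section and the next, $(a,b,\infty)$ is a hyperbolic triple and $p$ is a prime dividing no finite entry of it. We embed $\Qbar\subset\C_p$, normalize $|p|=1/p$, and measure lengths using $\log_p$.

\subsection{Skeletons}

Our reference for the following facts is Baker--Payne--Rabinoff \cite[\S\S 3--5]{BPR}. By \eqref{eqn:RH}, we have
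\begin{equation}\label{eqn:stable}
2g-2+\#S\geq\chi d>0,
\end{equation}
so $(X,S)$ has a stable marked model over the valuation ring of $\C_p$. Its dual graph is a connected metric graph $\Sigma$ inside the Berkovich curve $X^\an$, called the \defi{skeleton}. It has a finite set $V$ of vertices, finitely many \defi{edges} of finite length, and one infinite \defi{leg} running to each $P\in S$. Legs are not counted as edges.

The components of $X^\an\smallsetminus(V\cup S)$ are open discs, one open annulus for each edge, and one punctured disc for each leg. No open disc in $X^\an\smallsetminus S$ meets $\Sigma$. There is a retraction $\tau\colon X^\an\to\Sigma\cup S$.

A point $x$ of type $2$ has a residue curve $C_x$, of genus $g(x)$, whose points $\xi$ are the directions at $x$. If $f$ is a rational function with $|f(x)|=1$ and reduction $\bar f$, then the slope of $\log_p|f|$ in the direction $\xi$ is $-\ord_\xi\bar f$. If $\xi$ leads into an open disc with boundary $x$, then $\ord_\xi\bar f$ is the number of zeros minus the number of poles of $f$ in that disc.

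For $v\in V$, put $\kappa(v):=2g(v)-2+\val(v)$, where the valency includes legs, and let $\kappa=0$ elsewhere. Then
\[ \kappa(v)\geq1,\qquad \val(v)\leq3\kappa(v),\qquad \sum_{v\in V}\kappa(v)=2g-2+\#S. \]

For a continuous, piecewise linear function $F$ on $\Sigma$, let $\Lap F(x)$ be the sum of its outgoing slopes at $x$. We regard $\Lap F$ and $\kappa$ as divisors on $\Sigma$. The logarithmic dualizing sheaf of the stable model gives a norm $\|\omega\|$ on differentials. On an edge or leg with coordinate $z$, this norm is $\|f\,dz/z\|=|f|$. For a nonzero function $f$ and a nonzero differential $\omega$, the \defi{slope formula} \cite[\S 2]{KRZB} (see also \cite{BN}) states that $\log_p|f|$ and $\log_p\|\omega\|$ are continuous and piecewise linear on $\Sigma$, with
\begin{equation}\label{eqn:slope}
\Lap\log_p|f|=\sum_{P\notin S}\ord_P(f)\,\tau(P),\qquad
\Lap\log_p\|\omega\|=\sum_{P\notin S}\ord_P(\omega)\,\tau(P)-\kappa.
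\end{equation}
Their eventual slopes along the leg to $P$ are $-\ord_P f$ and $-1-\ord_P\omega$.

If $f=\sum_j c_jz^j$ near a point of an edge or leg, then at that point
\begin{equation}\label{eqn:laurent}
|f|=\max_j|c_j||z|^j,\qquad \|df\|=\max_j|jc_j||z|^j.
\end{equation}
Such an expansion exists at all but finitely many points, so by continuity $\|df\|\leq|f|$ on $\Sigma$.

\subsection{Two functions on the skeleton}

Let $\zeta\in\PP^{1,\an}$ be the Gauss point. Its complement is the disjoint union of the open residue discs. We call $x\in X^\an$ \defi{central} if $\varphi(x)=\zeta$. Then $\varphi$ reduces to a nonconstant map $\bar\varphi\colon C_x\to\PP^1$, and we let $\mu(x)$ be its degree. We put $\mu(x):=0$ at all other points. Thus $\sum_x\mu(x)=d$.

\begin{lemma}\label{lem:central}
Every central point is a vertex of $\Sigma$.
\end{lemma}

\begin{proof}
Suppose that $x\notin V$ is central. Then $C_x\simeq\PP^1$, and all but at most two directions at $x$ lead into open discs that miss $S$. In such a disc, $\varphi$ has no poles, the zeros of $\varphi$ have orders divisible by $a$, and the zeros of $1-\varphi$ have orders divisible by $b$. (Divisibility by $\infty$ means that there are no such zeros.) So $\bar\varphi$ has the same three properties away from two points of $C_x$.

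Write $\bar\varphi=\psi^{p^j}$ with $\psi$ separable, of degree $n$. By our assumption on $p$, the map $\psi$ has these properties too. Hence $\#\psi^{-1}(\{0,1,\infty\})\leq n/a+n/b+2<n+2$. But the Riemann--Hurwitz formula shows that this set has at least $n+2$ elements.
\end{proof}

Let $f_0:=1/\varphi$, $f_1:=1/(1-\varphi)$, and $f_\infty:=\varphi$, and put $r_t:=\max(0,\log_p|f_t|)$. At any point, at most one of $r_0,r_1,r_\infty$ is positive. Let $s\in\{1,2,3\}$ be the number of $t$ with $m(t)=\infty$. We define functions on $\Sigma$ by
\begin{equation}\label{eqn:hu}
h:=\sum_{m(t)=\infty}r_t,\qquad
u:=-\log_p\|d\varphi\|-\Bigl(1-\frac1a\Bigr)r_0-\Bigl(1-\frac1b\Bigr)r_1+r_\infty,
\end{equation}
and an effective divisor by $\rho:=\sum_{P\notin S}\rho_P\,\tau(P)$.

\begin{prop}\label{prop:hu}
The functions $h$ and $u$ are nonnegative, and the following statements hold.
\begin{enumerate}[\upshape (a)]
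\item The function $h$ is linear with integer slope on each edge and leg, it vanishes at central vertices, and $\Lap h=s\mu$. It has slope $e_P$ on the leg to a cusp $P$, and it vanishes on all other legs.
\item We have $\Lap u=\kappa-\chi\mu-\rho$. In particular, $u$ is concave on each edge and leg. Its eventual slope on the leg to $P$ is $1/m_P+\rho_P$.
\item If $h$ has slope $n\neq0$ on an edge or leg, then $u\leq\ord_p(n)$ on its closure. In particular, $u(v)\leq\log_p\mu(v)$ at each central vertex $v$.
\item We have $u+h>0$ in the interior of each edge.
\end{enumerate}
\end{prop}

\begin{proof}
From \eqref{eqn:hu} we find
\begin{equation}\label{eqn:ucases}
u=\begin{cases}
-\log_p\|df_t/f_t\|+r_t/m(t), & \text{where $r_t>0$;}\\
-\log_p\|d\varphi\|, & \text{where $r_0=r_1=r_\infty=0$.}
\end{cases}
\end{equation}
Since $\|df\|\leq|f|$, we get $u\geq0$.

By Lemma \ref{lem:central}, each component $W$ of $X^\an\smallsetminus(V\cup S)$ is mapped by $\varphi$ into a single residue disc. Let $m(t)=\infty$, so that the poles of $f_t$ lie in $S$. On $W$, either $r_t=0$, or else $f_t$ is a unit and $r_t=\log_p|f_t|$. So $r_t$ is linear with integer slope on edges and legs, and constant on the discs. In particular, $\Lap r_t(v)$ equals the sum of the slopes of $r_t$ over all directions at $v$ in $X^\an$. Near a noncentral vertex, $r_t$ is $0$ or $\log_p|f_t|$, so this sum is $0$. At a central vertex, the sum is the number of poles of $\bar f_t$, which is $\mu(v)$. Thus $\Lap r_t=\mu$. The assertions about legs can be read off near the points of $S$. This proves (a).

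For (b), use $\log_p|\varphi|=r_\infty-r_0$ and $\log_p|1-\varphi|=r_\infty-r_1$ to write
\[ u=-\log_p\|d\varphi\|+\Bigl(1-\frac1a\Bigr)\log_p|\varphi|+\Bigl(1-\frac1b\Bigr)\log_p|1-\varphi|-\chi r_\infty. \]
Now apply \eqref{eqn:slope} and $\Lap r_\infty=\mu$. A point $P\notin S$ contributes $1-e_P/m(\varphi(P))=-\rho_P$ at $\tau(P)$. The eventual slope on the leg to $P\in S$ is $e_P/m(\varphi(P))=1/m_P+\rho_P$.

For (c), on the given edge or leg we have $h=\log_p|f_t|$ for some $t$ with $m(t)=\infty$. The dominant term of the unit $f_t$ has exponent $\pm n$, so \eqref{eqn:laurent} gives $\|df_t\|\geq|n||f_t|$. The bound follows from \eqref{eqn:ucases} and continuity. At a central vertex $v$, the outgoing slopes of $r_\infty$ are nonnegative integers with sum $\mu(v)$, so one of them lies between $1$ and $\mu(v)$.

For (d), suppose that the annulus of the edge maps into the residue disc of $t\in\PP^1(\C_p)$. If $t$ can be taken in $\{0,1,\infty\}$, then $r_t>0$, so either $h>0$ or $u\geq r_t/m(t)>0$. Otherwise $\|d\varphi\|\leq|\varphi-t|<1$, so $u>0$.
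\end{proof}

\subsection{Rational points}

Let $L\subset\C_p$ be an extension of $\Q_p$ of degree at most $\nu$ that contains $K$, and let $q$ be the size of its residue field. We use the following theorem of Stoll \cite[Theorem 4.1, Proposition 5.3]{Stoll}: the set $X(L)$ is covered by $O(q(g+1))$ open discs and open annuli, each embedded in $X^\an$ by a coordinate defined over $L$.

That reference concerns higher genus, but the cases $g\leq1$ are immediate. For $\PP^1$, take the $q+1$ residue discs. For a Tate curve, take $q-1$ discs and one annulus. For any other elliptic curve, take the residue discs of the N\'eron model, which has at most four rational components.

Let $S_0\subset X(L)$ be finite with $2g-2+\#S_0>0$, and define $\Sigma_0,V_0,\val_0,\kappa_0,\tau_0$ as above for $(X,S_0)$. We call $v\in V_0$ \defi{standard} if $g(v)=0$, $\val_0(v)\leq q+1$, and every edge of $\Sigma_0$ at $v$ has length at least $1/\nu$.

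\begin{lemma}\label{lem:standard}
The sum of $\kappa_0(v)$ over the nonstandard vertices is $O(q^2(g+1))$.
\end{lemma}

\begin{proof}
Let $W$ be one of the covering discs or annuli. Let $T_W\subset W$ be the tree spanned by $S_0\cap W$ and the one or two ends of $W$. Its complement in $W$ is a union of open discs missing $S_0$, so $\Sigma_0\cap W\subseteq T_W$.

A vertex of $\Sigma_0$ in $W$ has genus $0$, so it is a branch point of $T_W$. It therefore corresponds to a disc with center in $L$ and radius in $|L^\times|$. At most $q+1$ branches of $T_W$ meet there, and two distinct such points are at distance at least $1/\nu$. So the vertex is standard unless one of its edges runs out of an end of $W$. Each end accounts for at most one such vertex. Hence $W$ contributes at most $2q$ to the sum.

It remains to treat the vertices in the compact graph $\Sigma'$ obtained by removing all the sets $W$ from $\Sigma_0$. Let $\ell$ be the number of directions in $\Sigma_0$ that leave $\Sigma'$. Each enters some $W$ through an end, so $\ell=O(q(g+1))$. Let $g_i$ be the genera of the components of $\Sigma'$, counting both cycles and genera of vertices. Then $\sum_i g_i\leq g$, and Euler's formula gives
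\[ \sum_{v\in V_0\cap\Sigma'}\kappa_0(v)=\sum_i(2g_i-2)+\ell\leq2g+\ell. \qedhere \]
\end{proof}

\section{Estimates}\label{sec:estimates}

We now suppose that $[K:\Q]\leq N$ and $p>N^2$. Let $L$ be the compositum of all extensions of $\Q_p$ of degree at most $N^2$. These extensions are tame, and the number of them of degree $j$ is $\sum_{e\mid j}e$. So $[L:\Q_p]\leq\nu$ for an integer $\nu$ that depends on $N$ but \emph{not on $p$}. The residue field of $L$ has size $q\leq p^\nu$.

Put $S_0:=S\cap X(L)$, so that $\#(S\smallsetminus S_0)\leq n_N$. If $2g-2+\#S_0\leq0$, then $\chi d\leq n_N$ by \eqref{eqn:stable}, and Theorem \ref{thm:main} holds for $\varphi$. We therefore assume that $2g-2+\#S_0>0$. Then $\Sigma$ is obtained from $\Sigma_0$ by attaching trees that lead to the points of $S\smallsetminus S_0$. Let
\[ D:=R+n_N+(g+1)\log(2d). \]
Implied constants in this section are effective and depend only on $a,b,N,p$.

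\subsection{Regular vertices}

The \defi{star} of $v\in V_0$ consists of $v$, the open edges and legs of $\Sigma_0$ at $v$, and the points of $S_0$ at the ends of these legs. Call $P\in X(\Qbar)$ a \defi{defect} if $P\in S\smallsetminus S_0$ or $\rho_P>0$. A vertex of $\Sigma$ is \defi{regular} if it is a standard vertex of $\Sigma_0$ whose star contains $\tau_0(P)$ for no defect $P$.

Let $v$ be regular. Then $v$ has the same edges and legs in $\Sigma$ as in $\Sigma_0$. By Proposition \ref{prop:hu}(b), the function $u$ is linear on each of them, it has slope $1/m_P$ on the leg to $P$, and
\begin{equation}\label{eqn:regular}
\Lap u(v)=\kappa(v)-\chi\mu(v).
\end{equation}

\begin{lemma}\label{lem:irregular}
The sum of $\kappa(v)$ over the irregular vertices is $O(D)$. So their number and their total valency are $O(D)$.
\end{lemma}

\begin{proof}
A positive $\rho_P$ is bounded below in terms of $a$ and $b$, so there are $O(D)$ defects. Each retracts to at most two stars. With Lemma \ref{lem:standard}, this shows that the sum of $\kappa_0$ over the irregular vertices in $V_0$ is $O(D)$. Finally, $\kappa=\kappa_0$ at regular vertices, and the totals of $\kappa$ and $\kappa_0$ differ by $\#(S\smallsetminus S_0)$.
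\end{proof}

\subsection{Local degrees}

The next lemma is the main use of hyperbolicity.

\begin{lemma}\label{lem:degree}
There is a constant $U\geq1$, depending on $a,b,N$ but not on $p$, such that every regular central vertex $v$ has $u(v)\leq U$. Moreover, $\mu(v)\leq M$ for a constant $M=O(1)$.
\end{lemma}

\begin{proof}
Since $u\geq0$ and the edges at $v$ have length at least $1/\nu$, each outgoing slope of $u$ at $v$ is at least $-\nu u(v)$. So Proposition \ref{prop:hu}(c) and \eqref{eqn:regular} give
\[ \chi p^{u(v)}\leq\chi\mu(v)\leq(q+1)(1+\nu u(v))\leq2p^\nu(1+\nu u(v)). \]
Hence either $u(v)\leq\nu$ or $\chi2^{u(v)-\nu}\leq2(1+\nu u(v))$. This bounds $u(v)$ in terms of $\chi$ and $\nu$, and the displayed inequality then bounds $\mu(v)$.
\end{proof}

\begin{lemma}\label{lem:mass}
The sum of $\mu(x)$ over the irregular vertices is $O(D)$.
\end{lemma}

\begin{proof}
We average the previous argument against test functions. For $T\geq0$, let $u_T:=\min(u,T)$. Where $u\leq T$, we have $\Lap u_T\leq\Lap u\leq\kappa-\chi\mu$. Where $u>T$, we have $\Lap u_T=0\leq\kappa$. Let $\psi\geq0$ be piecewise linear on $\Sigma$ and constant on the legs. Since $u_T$ is eventually constant on each leg, summation by parts gives $\sum\psi\,\Lap u_T=\sum u_T\,\Lap\psi$. Therefore
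\begin{equation}\label{eqn:test}
\chi\sum_{u(x)\leq T}\psi(x)\mu(x)\leq\sum_x\psi(x)\kappa(x)+T\sum_x\max(0,-\Lap\psi(x)).
\end{equation}

For $v\in V_0$, let $\psi_v$ be the function on $\Sigma_0$ that is $1$ at $v$, is $0$ at the other vertices, is linear on edges, and is constant on legs. Extend it by composing with $\tau_0$. Then $\sum_v\psi_v=1$, and
\[ \sum_x\psi_v(x)\kappa(x)=\kappa_0(v)+\beta_v,\qquad\text{where }\beta_v:=\sum_{P\in S\smallsetminus S_0}\psi_v(P). \]
Note that $\sum_v\beta_v\leq n_N$. Assign each irregular central vertex $x$ to some $v\in V_0$ with $\psi_v(x)\geq1/2$. This $v$ is irregular: either $x=v$, or $\tau_0(x)$ is a point of the star of $v$ to which a point of $S\smallsetminus S_0$ retracts. Let $\mu_v$ be the sum of $\mu(x)$ over the vertices assigned to $v$.

Suppose that $v$ is standard and $\mu_v>0$. Apply \eqref{eqn:test} with $\psi=\psi_v$ and $T=\log_p\mu_v$. Each $x$ assigned to $v$ has $u(x)\leq T$ by Proposition \ref{prop:hu}(c), so
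\[ \chi\mu_v/2\leq q+\beta_v+(q+1)\nu\log_p\mu_v. \]
Thus $\mu_v=O(1+\beta_v)$. By Lemma \ref{lem:irregular}, these vertices contribute $O(D)$ in total.

For the nonstandard vertices, let $\psi$ be the sum of their functions $\psi_v$, and take $T=\log_pd$. This $\psi$ is nonconstant only on edges of $\Sigma_0$ joining a nonstandard vertex to a standard one. There are $O(g+1)$ such edges by Lemma \ref{lem:standard}, each of length at least $1/\nu$. So the right side of \eqref{eqn:test} is $O(D)$, as required.
\end{proof}

\subsection{Deep vertices}

For $v\in V$, let $\kappa'(v):=\kappa(v)-\sum_P1/m_P$, the sum over the legs at $v$. By \eqref{eqn:RH}, we have $\sum_v\kappa'(v)=\chi d+R>0$. Call $v$ a \defi{fork} if it has genus $0$ and valency $3$ and carries two legs with $m_P=2$ and one edge. A fork has $\kappa'(v)=0$, so no two forks are adjacent. Any other vertex that lies on an edge has $\kappa'(v)\geq1/6$, the extreme case being one edge and two legs with $m_P=2,3$.

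At a regular noncentral vertex $v$, equation \eqref{eqn:regular} becomes
\begin{equation}\label{eqn:edgesum}
\text{(sum of the outgoing slopes of $u$ along the edges at $v$)}=\kappa'(v).
\end{equation}
In particular, $u$ is constant on the edge of a regular noncentral fork.

Call a vertex \defi{good} if it is regular and $u(v)\leq U$. Call it \defi{$j$-deep} if every vertex that can be reached from it along at most $j$ edges is good.

\begin{lemma}\label{lem:deep}
For each fixed $j\geq0$, the vertices that are not $j$-deep have total valency $O(D)$, and the sum of $\kappa$ over them is $O(D)$.
\end{lemma}

\begin{proof}
We may suppose that $\Sigma$ has an edge, since otherwise it has only one vertex. Let $Z$ be the set of vertices with $u>U$. We bound the outgoing slopes of $u$ at $Z$ using concavity.

If an edge has both ends in $Z$, its two outgoing slopes add up to the mass of $\rho$ in its interior. If it has one end in $Z$, the average slope from that end is negative, so the outgoing slope there is at most this mass. On the leg to $P$, the outgoing slope is $1/m_P+\rho_P$ plus the mass of $\rho$ in the interior of the leg. Summing Proposition \ref{prop:hu}(b) over $Z$ therefore gives
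\[ \sum_{v\in Z}\kappa'(v)\leq R+\chi\sum_{v\in Z}\mu(v). \]
The central vertices in $Z$ are irregular by Lemma \ref{lem:degree}, so the right side is $O(D)$ by Lemma \ref{lem:mass}.

Thus $Z$ contains $O(D)$ vertices that are not forks, and by Lemma \ref{lem:irregular} their total valency is $O(D)$. A regular fork in $Z$ is noncentral, so its neighbor lies in $Z$ and is not a fork. Hence $\#Z=O(D)$, which with Lemma \ref{lem:irregular} proves the case $j=0$. A vertex that is $j$-deep but not $(j+1)$-deep is good and is adjacent to a vertex that is not $j$-deep. Good vertices have genus $0$ and valency at most $q+1$, so the lemma follows by induction.
\end{proof}

Put $\delta:=1/(6(q+1))$ and $k:=\lceil\nu U/\delta\rceil+2$. We call a vertex \defi{wild} if it is central and has $u(v)>0$.

\begin{lemma}\label{lem:climb}
Let $v$ be a $k$-deep vertex with $u(v)+h(v)>0$. Then there is a path of at most $k$ edges from $v$ to a wild vertex. If $h(v)>0$, the path can be chosen of length at most $U/\delta$.
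\end{lemma}

\begin{proof}
Let $x$ be a good vertex that is neither central nor a fork. It lies on an edge, because $\Sigma$ has a central vertex. By \eqref{eqn:edgesum}, the function $u$ has slope at least $\delta$ along some edge at $x$. The other end $x'$ of this edge has $u(x')\geq u(x)+\delta/\nu$. If $x'$ is good and noncentral, then it is not a fork, since $u$ is not constant on the edge, and we can repeat the step. As $0\leq u\leq U$ at good vertices, a walk of this kind through good vertices has at most $\nu U/\delta$ edges and length at most $U/\delta$. So if $x$ is $(k-1)$-deep, the walk ends at a central vertex, which is wild.

This proves the lemma when $v$ is neither central nor a fork, and in particular when $h(v)>0$. In the remaining cases $h(v)=0$, so $u(v)>0$. If $v$ is central, it is wild. If $v$ is a noncentral fork, its neighbor is not a fork and has the same value of $u$. That neighbor is either wild or the start of a walk as above.
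\end{proof}

\subsection{Narrow cusps}

\begin{prop}\label{prop:narrow}
There is a constant $B_p\geq1$, depending only on $a,b,N,p$, that bounds the absolute value of every slope of $h$ at every $k$-deep vertex. In particular, only $O(D)$ cusps have width greater than $B_p$.
\end{prop}

\begin{proof}
Let $x$ be good. Since $h\geq0$, each outgoing slope $n$ of $h$ at $x$ is at least $-\nu h(x)$. There are at most $q+1$ slopes, and their sum is $s\mu(x)\leq3M$. Hence
\begin{equation}\label{eqn:harnack}
|n|\leq3M+q\nu h(x).
\end{equation}
It therefore suffices to bound $h(v)$ when $v$ is $k$-deep and $h(v)>0$. Take the path $v=v_0,\dots,v_j$ given by Lemma \ref{lem:climb}. We have $j\leq k$ and $h(v_j)=0$, and \eqref{eqn:harnack} gives
\[ h(v_{i-1})\leq h(v_i)+\frac U\delta\bigl(3M+q\nu h(v_i)\bigr). \]
So $h(v)=O(1)$. The last assertion follows from Proposition \ref{prop:hu}(a) and Lemma \ref{lem:deep}.
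\end{proof}

\subsection{Wide cusps}

For $B\geq1$, let $w(B)$ be the number of cusps of width greater than $B$.

\begin{prop}\label{prop:wide}
If $p\geq3\nu UB+1$, then $d=O(D+w(B))$.
\end{prop}

\begin{proof}
Let $\ell$ be the number of $(k+1)$-deep wild vertices. We first show that $d=O(D+\ell)$. If $\Sigma$ has no edge, this follows from \eqref{eqn:stable} and Lemma \ref{lem:irregular}. Otherwise, let $v$ be $(2k+2)$-deep and choose an edge at $v$. The function $u+h$ is linear on this edge, so by Proposition \ref{prop:hu}(d) it is positive at one end. By Lemma \ref{lem:climb}, a path of at most $k+1$ edges through good vertices joins $v$ to a wild vertex, which is $(k+1)$-deep. Good vertices have bounded valency, so there are $O(\ell)$ such vertices $v$. Lemma \ref{lem:deep} now gives
\[ \chi d\leq\sum_{v\in V}\kappa(v)=O(D+\ell). \]

Let $G$ be the set of $k$-deep vertices, and let $G^+$ be the subset on which $h>0$. Let $E$ be the number of edges joining a wild vertex of $G$ to a vertex of $G^+$. Each wild vertex has an edge or leg along which $h$ increases, and by Proposition \ref{prop:hu}(c) every such slope is divisible by $p$. A leg of this kind leads to a cusp of width at least $p>B$. Hence $\ell\leq E+w(B)$, and it remains to bound $E$.

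The vertices of $G^+$ are noncentral, so they satisfy $\Lap u=\kappa$ and $\Lap h=0$. We sum each equation over $G^+$. Edges inside $G^+$ cancel. There are $O(D)$ edges from $G^+$ to $V\smallsetminus G$, and $u$ and $h$ have bounded slopes on them, by goodness of both ends and Proposition \ref{prop:narrow}. Every other edge leaving $G^+$ ends at a vertex $x\in G$ with $h(x)=0$. There $\Lap h(x)>0$, so $x$ is central. Along such an edge, in the direction of $x$:
\begin{itemize}
\item if $x$ is wild, then $u$ has slope at most $\nu U$ and $h$ has slope at most $-p$;
\item if $x$ is not wild, then $u(x)=0$, so both $u$ and $h$ have slope at most $0$.
\end{itemize}
Finally, every leg at $G^+$ leads to a cusp $P$, and on it $u$ and $h$ have slopes $0$ and $e_P$. Let $S^+$ be the set of these cusps. The two sums give
\[ \#S^+\leq3\sum_{v\in G^+}\kappa(v)\leq3\nu UE+O(D),\qquad
pE\leq\sum_{P\in S^+}e_P+O(D). \]
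By Proposition \ref{prop:narrow}, we have $\sum_{P\in S^+}e_P\leq B\,\#S^++B_p\,w(B)$. Since $B<p$, it follows that
\[ E\leq(p-3\nu UB)E=O(D+w(B)). \qedhere \]
\end{proof}

\subsection{Proof of main result}

\begin{proof}[Proof of Theorem \textup{\ref{thm:main}}]
Choose a prime $p_1>N^2$ that divides no finite entry of $(a,b,\infty)$, and put $B:=B_{p_1}$. The constants $\nu$ and $U$ do not depend on the prime, so we can choose a second such prime $p_2\geq3\nu UB+1$. Both primes depend only on $a,b,N$.

As noted at the start of this section, we may assume that $2g-2+\#S_0>0$ at both primes. Proposition \ref{prop:narrow} at $p_1$ gives $w(B)=O(D)$. Proposition \ref{prop:wide} at $p_2$ then gives
\[ d\leq C_1\bigl(R+n_N+(g+1)\log(2d)\bigr) \]
for an effective constant $C_1=C_1(a,b,N)\geq1$. With $z:=4C_1(g+1)$, we have $\log(2d)\leq\log z+2d/z$. Therefore
\[ d\leq2C_1\bigl(R+n_N+(g+1)\log z\bigr), \]
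which is the required bound.
\end{proof}

\begin{remark}
The proof uses only that $X$, and the cone points not counted by $n_N$, are defined over a fixed extension of $\Q_p$ of degree at most $\nu$ for each of $p=p_1,p_2$.
\end{remark}

\section{Applications and examples}\label{sec:examples}

\subsection{Subgroups and polynomials}

\begin{proof}[Proof of Theorem \textup{\ref{thm:groups}}]
Suppose that no such constants exist. Then there are subgroups $\Gamma_i\leq\Delta(a_i,b_i,c_i)$ of hyperbolic triangle groups, with models over fields of degree at most $N$, such that $\max(a_i,b_i,c_i)\geq i$ and $d_i/(1+n_{N,i}+g_i\log g_i)\to\infty$. After permuting $0,1,\infty$ and passing to a subsequence, each entry is constant or tends to $\infty$, and the limit is a triple $(a,b,\infty)$. Its entries are at least those of each $(a_i,b_i,c_i)$, so it is hyperbolic.

Consider the Belyi map of $\Gamma_i$ relative to the limit triple. It still has $R=0$. The only new cone points lie over an entry that tends to $\infty$ and have ramification index equal to that entry, so there are $o(d_i)$ of them. Theorem \ref{thm:main} gives
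\[ d_i\leq C(1+n_{N,i}+g_i\log g_i)+o(d_i), \]
a contradiction. The last assertion follows because a finitely generated group has finitely many subgroups of each index.
\end{proof}

\begin{proof}[Proof of Corollaries \textup{\ref{cor:planar}} and \textup{\ref{cor:abc}}]
Take $X=\PP^1_\Q$, so that Theorem \ref{thm:main} reads
\[ R+n_N\geq d/C-1. \]
With the triple $(\infty,\infty,\infty)$ and $R=0$, this is Corollary \ref{cor:planar}.

For Corollary \ref{cor:abc}(a), use the same triple and $\varphi=A/(A+B)$, which has degree $d$. For (b), use the triple $(3,2,\infty)$ and $\varphi=A^3/(A^3-B^2)$, which has degree $d=6k$. For (c), use $(3,2,\infty)$ and $\varphi=j/1728$. By semistability, this map has degree $d$, and its ramification indices over $0$ and $1$ are divisible by $3$ and $2$.

In each case $S\subseteq Z\cup\{\infty\}$, so \eqref{eqn:RH} gives $\#Z\geq\chi d+R+1$. Hence
\[ |Z|_N\geq\#Z+n_N\geq(\chi+1/C)\,d. \qedhere \]
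\end{proof}

\subsection{Examples}

\begin{example}
Hyperbolicity is necessary. For $(a,b,c)=(3,3,3)$, $(2,3,6)$, or $(2,4,4)$, let $\alpha\colon E\to\PP^1$ be the quotient map over $\Q$ used by Radosevich--Voight \cite[\S 3.1]{RV}. Multiplication by $n$ on $E$ descends to $\varphi_n\in\Q(x)$ of degree $n^2$, with $\varphi_n\circ\alpha=\alpha\circ[n]$. Since $[n]$ is unramified, $\varphi_n$ has $R=0$ and cone points exactly $0,1,\infty$. So $R=n_N=g=0$ while $d$ is unbounded. The Chebyshev polynomials do the same for $(2,2,\infty)$. When $\chi=0$, the local degree $\mu$ drops out of \eqref{eqn:regular}, and the argument of Lemma \ref{lem:degree} no longer bounds it.
\end{example}

\begin{example}
The term $n_N$ is necessary, even for maps over $\Q$. The Belyi map $x\mapsto x^d$ has $R=g=0$ for the triple $(\infty,\infty,\infty)$. This example also shows that the constant $M$ in Lemma \ref{lem:degree} must grow with $p$: for $d=p-1$, all cusps are rational over $\Q_p$ and the skeleton has one vertex, with $\mu=p-1$.
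\end{example}

\begin{example}\label{ex:genus}
The genus term is necessary. For an odd prime $\ell$, the subgroup $\Gamma(2)\cap\Gamma_0(\ell)$ has index $d=\ell+1$ in $\Gamma(2)\simeq\Delta(\infty,\infty,\infty)$. Its curve is $X_0(4\ell)$, which has six cusps, all rational. So $R=n_N=0$ and $d=2g+4$. Thus $g\log g$ in Theorem \ref{thm:main} cannot be replaced by any function that is $o(g)$.
\end{example}

\end{document}
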